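\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\mm{\mathcal{M}}
\def\jj{\mathcal{J}}
\def\oo{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\db{\overline{\partial}}
\def\bal{\boldsymbol{\alpha}}
\def\bbe{\boldsymbol{\beta}}
\def\ba{\mathbf{a}}
\def\bff{\mathbf{f}}
\def\bu{\mathbf{u}}
\def\bs{\mathbf{s}}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}

\begin{document}

\title[Degeneracy of the Hain-Reed form]{Degeneracy of the Hain-Reed form and families of Riemann surfaces with constant Ceresa class}
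\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ceresa cycle defines a section $\nu$ of a torus bundle over the moduli space $\mm_g$, and hence a natural $2$-form, the Hain-Reed form. This form is known to be non-degenerate at a general point, and along the hyperelliptic locus its null space has dimension at least $2g-1$. We prove that at every non-hyperelliptic Riemann surface the null space has dimension at most three. The bound is sharp, and it improves to one if the Clifford index is at least three. If moreover $g\geq 12$ and the Wahl map is surjective, we prove that $\nu$ is not constant along any arc. As consequences we bound the dimension of non-hyperelliptic families with torsion Ceresa class independently of the genus, and we obtain an explicit Zariski open set on which the height inequality of Gao and Zhang for Gross-Schoen cycles holds.
\end{abstract}

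\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction} \label{intro}

Fix an integer $g\geq 3$ and a closed oriented surface $\Sigma$ of genus $g$, and put $H=H_1(\Sigma,\zz)$. Wedging with the symplectic class embeds $H$ in $\wedge^3H$, and the quotient determines a bundle of real tori $\jj_1/\jj_0$ over the moduli space $\mm_g$. The Abel-Jacobi class of the Ceresa cycle $C-C^-$ in the jacobian of a Riemann surface $C$ gives a section $\nu$ of this bundle. It is twice the harmonic volume of B.~Harris \cite{harris}, \cite{pu}. On Teichm\"uller space, $\nu$ is a real analytic map to a fixed torus, so it makes sense to ask where $\nu$ is constant.

The pullback along $\nu$ of the parallel symplectic form is the \emph{Hain-Reed form} \cite{hr}. It is a non-zero multiple of N.~Kawazumi's form $e_1^J$ \cite{kaw}. In \cite{dj}, R.~de Jong expresses it in terms of the Arakelov metric and the second variation of the Kawazumi-Zhang invariant $a_g$. The form is semi-definite \cite{hain_normal}, and its null space at $C$ is
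\[ W_C=\ker d\nu\subset H^1(C,T_C)\, . \]
The form vanishes on the hyperelliptic locus \cite[Section~10]{dj}, so that $\dim W_C\geq 2g-1$ there. The subject of this paper is its degeneracy at all other points. Generically, the situation is understood.

\begin{thm} (Hain \cite{hain_rank}, Gao-Zhang \cite{gz}) We have $W_C=0$ for $C$ in a dense subset of $\mm_g$ that is open in the analytic topology.
\end{thm}

The question has an arithmetic meaning. For a curve $C$ over $\overline{\qq}$, S.~Zhang \cite{zh} computed the height of the canonical Gross-Schoen cycle $\Delta_C$ as
\begin{equation} \label{zhang}
\langle \Delta_C,\Delta_C\rangle=\frac{2g+1}{2g-2}\,\omega_a^2-\varphi(C)\, .
\end{equation}
Here $\omega_a$ is the admissible dualizing sheaf, and $\varphi(C)$ is a weighted sum of local invariants, the archimedean ones being $2\pi a_g$. The Hain-Reed form is, up to a constant factor, the curvature form of this height. Let $\mm_g^{\rm amp}$ be the set of points of $\mm_g$ that lie on no germ of an analytic curve along which $\nu$ is constant.

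\begin{thm} \label{gaozhang} (Gao-Zhang \cite{gz}, see also \cite{gz2}) The set $\mm_g^{\rm amp}$ is Zariski open and dense. There are constants $\epsilon>0$ and $c$ such that $\langle \Delta_C,\Delta_C\rangle\geq \epsilon\, h_{\rm Fal}(C)-c$ for all $C\in\mm_g^{\rm amp}(\overline{\qq})$.
\end{thm}

These theorems do not say which curves are exceptional, and the hyperelliptic ones are not the only exceptions. One-parameter families with torsion Ceresa class were found in genus four and five by C.~Qiu and W.~Zhang \cite{qz}, and in genus three by J.~Laga and A.~Shnidman \cite{ls}. The general structure of the torsion locus is studied by M.~Kerr and S.~Tayou \cite{kt}. The best bound known to us on the size of a non-hyperelliptic family with torsion Ceresa class is due to G.~P.~Pirola and F.~Zucconi \cite{pz}, building on A.~Collino and Pirola \cite{cp}: for $g\geq4$ it has dimension at most $2g-2$. Their result applies more generally to algebraically trivial Ceresa cycles.

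Our first result gives a bound that is independent of the genus and valid at every point. For $\xi\in H^1(C,T_C)$ let $A_\xi$ be the symmetric bilinear form $(\alpha,\beta)\mapsto\int\xi\alpha\beta$ on $H^0(C,K_C)$. This is the derivative of the period matrix in the direction $\xi$.

\begin{thm} \label{main1} Let $C$ be a non-hyperelliptic compact Riemann surface of genus $g\geq 3$.
\begin{itemize}
\item[(i)] For every non-zero $\xi\in W_C$ the form $A_\xi$ has rank at least $g-1$.
\item[(ii)] We have $\dim W_C\leq 3$. Equality holds for the Fermat quartic.
\item[(iii)] If the Clifford index of $C$ is at least three, then $\dim W_C\leq 1$.
\end{itemize}
\end{thm}

Thus $C$ is hyperelliptic if and only if the Hain-Reed form has corank at least four at $C$. The hypothesis in (iii) says that $C$ has gonality at least five and is not a smooth plane sextic.

Our second result deals with the one remaining direction. Recall the Wahl map
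\[ \Wr\colon \wedge^2H^0(C,K_C)\to H^0(C,K_C^3)\, ,\qquad \Wr(\alpha,\beta)=\alpha\beta'-\beta\alpha'\, . \]
For $g\geq 12$ let $\mm_g^{W}$ be the Zariski open set of curves of Clifford index at least three whose Wahl map is surjective. It is non-empty by \cite{chm}. By \cite{wahl} and \cite{abs}, a curve of genus $g\geq12$ and Clifford index at least three lies outside $\mm_g^W$ precisely when its canonical model is a hyperplane section of a surface other than a cone.

\begin{thm} \label{main2} Let $g\geq 12$. A smooth path in Teichm\"uller space that lies over $\mm_g^W$, and along which $\nu$ is constant, is itself constant. In particular $\mm_g^W\subset\mm_g^{\rm amp}$.
\end{thm}

As far as we know, this is the first algebro-geometric condition that guarantees membership of $\mm_g^{\rm amp}$ in all large genera. In Section \ref{torsion} we deduce the following.

\begin{cor} \label{cor1} Let $Y\subset\mm_g$ be an irreducible subvariety, not contained in the hyperelliptic locus, along which $\nu$ is locally constant, for instance torsion. Then $\dim Y\leq 3$. If $Y$ contains a curve of Clifford index at least three, then $\dim Y\leq 1$. If $Y$ meets $\mm_g^W$, then $Y$ is a point.
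\end{cor}

\begin{cor} \label{cor2} Let $C$ be a complex curve whose field of moduli has transcendence degree $d$ over $\qq$. The Ceresa cycle of $C$ has infinite order in the Chow group in each of the following cases: $C$ is non-hyperelliptic and $d\geq 4$; the Clifford index is at least three and $d\geq 2$; $C\in\mm_g^W$ and $d\geq 1$.
\end{cor}

\begin{cor} \label{cor3} Let $g\geq 12$, and fix real numbers $n$ and $B$. Up to isomorphism over $\overline{\qq}$, only finitely many curves in $\mm_g^W$ are defined over a number field of degree at most $n$ and satisfy $\langle \Delta_C,\Delta_C\rangle\leq B$.
\end{cor}

The method of \cite{cp} and \cite{pz} draws \emph{linear} relations, the vanishing of adjoint forms, from the condition $d\nu(\xi)=0$. We use these in Section \ref{single}. Our new ingredient is a \emph{quadratic} relation. The condition forces certain variations of abelian integrals to lift to holomorphic sections of an orthogonal vector bundle whose rank does not depend on $g$. The Gram matrix of these sections is constant, because $C$ is compact, and it has small rank. Most of the sections are therefore isotropic, and this conflicts with the geometry of the canonical curve. The rank is three for a single direction (Section~\ref{single}), five for a pencil of directions (Section~\ref{pencils}), and seven for the second-order jet of a path (Section~\ref{paths}). \\

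\emph{Conventions.---} We write $K$ and $T$ for the canonical and tangent bundles of $C$, put $E=H^0(K)$, and let $I_n$ be the kernel of $\Sym^nE\to H^0(K^n)$. In a local coordinate $x$ we identify tensors with their coefficients, and a prime denotes $\partial/\partial x$. If $\mu$ is a $(0,1)$-form with values in $T^n$ and $q$ is a section of $K^{n+1}$, then $\int\mu q$ means $\int_C\mu q\,dx\wedge d\bar x$. By Serre duality, every linear form on $H^0(K^{n+1})$ arises from some $\mu$, and $\mu$ is $\db$-exact if and only if this linear form is zero.

The Clifford index $\Cliff(C)$ is the minimum of $\deg L+2-2h^0(L)=g+1-h^0(L)-h^1(L)$ over line bundles with $h^0(L),h^1(L)\geq2$. It is at most $(g-1)/2$. We use the following classical results \cite[Chapter~III]{acgh}. By Noether's theorem, $\Sym^nE\to H^0(K^n)$ is surjective if $C$ is non-hyperelliptic. By Petri's theorem, $I_2$ generates the canonical ideal if $\Cliff(C)\geq2$. By Clifford's theorem, $2h^0(L)\leq\deg L+2$ if $0\leq\deg L\leq 2g-2$, and on a non-hyperelliptic curve equality holds only for $\oo$ and $K$.

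\section{Abelian integrals and the harmonic volume} \label{integrals}

Let $\cA$ be the space of smooth complex functions $a$ on the universal cover of $\Sigma$ such that $da$ descends to $\Sigma$. Taking the class of $da$ gives an exact sequence
\[ 0\to C^\infty(\Sigma)\to\cA\to H^1(\Sigma,\CC)\to 0\, . \]
Let $\sigma\colon H^1(\Sigma,\CC)\to\cA$ be a linear splitting. There is a unique alternating trilinear form $\Phi=\Phi_\sigma$ on $\cA$ that vanishes when all three arguments lie in the image of $\sigma$, and that satisfies
\begin{equation} \label{Phi}
\Phi(f,a,b)=\int_\Sigma f\,da\wedge db\, ,\qquad f\in C^\infty(\Sigma)\, ,\ a,b\in\cA\, .
\end{equation}
Indeed, if $a\in C^\infty(\Sigma)$, the right hand side is alternating in $f,a$ by Stokes's theorem. For a second splitting $\sigma'$ we let $\Phi[\sigma']\in\wedge^3H_\CC$ be the pullback of $\Phi$ along $\sigma'$.

Given a complex structure on $\Sigma$, we call $\sigma$ \emph{harmonic} if it commutes with complex conjugation and all forms $d\sigma(u)$ are harmonic. A harmonic splitting is the same as a lift to the universal covers of an Abel-Jacobi embedding $\Sigma\to H_\rr/H$. Two of them differ by a constant $c\in H_\rr$. By (\ref{Phi}), adding $c$ to $\sigma'$ changes $\Phi[\sigma']$ by the wedge product of $c$ with the symplectic class.

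Let $C_t$ be a smooth family of complex structures on $\Sigma$, with $t$ real, and let $\sigma_t$ be a smooth family of harmonic splittings. The derivative $\dot\sigma_t$ takes values in $C^\infty(\Sigma)$, so
\begin{equation} \label{flux}
\frac{d}{dt}\Phi[\sigma_t](u,v,w)=\int_\Sigma\dot\sigma_t(u)\,d\sigma_t(v)\wedge d\sigma_t(w)+\text{cyclic permutations}\, .
\end{equation}
The right hand side is the rate at which the Abel-Jacobi image of $\Sigma$ sweeps out the constant $3$-form $u\wedge v\wedge w$. The image of this curve under inversion sweeps out the opposite amount. The definition of the Abel-Jacobi class of the Ceresa cycle thus gives the following.

\begin{lem} \label{derivative} Up to a universal sign, the derivative of $\nu(C_t)$ is twice the class of $\frac{d}{dt}\Phi[\sigma_t]$ in $\wedge^3H_\rr/H_\rr$.
\end{lem}

The next statement is a form of Harris's variational formula \cite{harris}.

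\begin{prop} \label{harris} Let $\xi$ be a smooth Beltrami differential on $C$. Its class lies in $W_C$ if and only if there is a linear map $\alpha\mapsto h_\alpha$ from $E$ to $C^\infty(C)$ such that $\xi\alpha-\db h_\alpha$ is harmonic for all $\alpha$, and
\begin{equation} \label{null}
\int_C(h_\alpha\beta-h_\beta\alpha)\wedge\bar\gamma=0\qquad\text{for all }\alpha,\beta,\gamma\in E\, .
\end{equation}
Such a map is unique.
\end{prop}
\begin{proof} Let $C_t$ be the complex structure whose holomorphic functions satisfy $\db z=t\xi\,\partial z$. Choose harmonic splittings $\sigma_t$ and put $h_\alpha=\dot\sigma_0[\alpha]$. Extend $\alpha$ to a smooth family $\alpha_t$ of holomorphic forms on $C_t$. Differentiating the Beltrami equation for $\sigma_t[\alpha_t]$ gives $\db h_\alpha+\db\sigma_0[\dot\alpha_0]=\xi\alpha$. Hence $\xi\alpha-\db h_\alpha$ is harmonic. This property determines $h$ up to a linear form on $E$, and each such change is realized by adding $tc$ to $\sigma_t$ for some $c\in H_\rr$.

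The wedge product of two holomorphic forms is zero. So at $t=0$ the form (\ref{flux}) vanishes on $\wedge^3E$, and its value on $(\alpha,\beta,\bar\gamma)$ is the integral in (\ref{null}). As it is real, it vanishes if and only if (\ref{null}) holds. By Lemma \ref{derivative}, this can be achieved by a choice of $c$ if and only if $d\nu(\xi)=0$. Finally, two solutions differ by a linear form $c$ on $E$ with $c(\alpha)\beta=c(\beta)\alpha$ for all $\alpha,\beta$, so $c=0$.
\end{proof}

In particular $W_C$ is the kernel of a complex linear and $\mathrm{Aut}(C)$-equivariant map
\begin{equation} \label{linear}
H^1(T)\to(\wedge^2E\otimes\overline{E})^*/E^*\, .
\end{equation}
The target is a single Hodge component of the primitive part of $\wedge^3H_\CC$. The Hodge-Riemann relations therefore show that the Hain-Reed form is semi-definite with null space $W_C$, as stated in the introduction.

\section{A cubic form attached to two null directions} \label{cubic}

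Fix a harmonic splitting $\sigma$ on $C$ and put $\Phi=\Phi_\sigma$. We lift $W_C$ linearly to a space of Beltrami differentials. For $\xi\in W_C$ let $h_{\xi,\alpha}$ be the functions of Proposition~\ref{harris}. By uniqueness they are bilinear in $\xi$ and $\alpha$. Define elements of $\cA$ by
\[ z_\alpha=\sigma[\alpha]\, ,\qquad y_{\xi,\alpha}=h_{\xi,\alpha}+\sigma[\xi\alpha-\db h_{\xi,\alpha}]\, . \]
Then $dz_\alpha=\alpha$ and $\db y_{\xi,\alpha}=\xi\alpha$. We have the identities
\begin{equation} \label{commute}
\Phi(z_\alpha,z_\beta,\cdot)=0\, ,\qquad\Phi(y_{\xi,\alpha},z_\beta,\cdot)=\Phi(y_{\xi,\beta},z_\alpha,\cdot)
\end{equation}
of linear forms on $\cA$. The first is clear on $C^\infty(\Sigma)$ and on the image of $\sigma$. The two sides of the second take the value $-\int f\xi\alpha\beta$ on $f\in C^\infty(\Sigma)$, they vanish on $z_\gamma$, and they agree on $\sigma[\bar\gamma]$ by (\ref{null}).

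\begin{prop} \label{G} For $\xi,\eta\in W_C$ the trilinear form
\[ G_{\xi,\eta}(\alpha,\beta,\gamma)=\Phi(y_{\xi,\alpha},z_\beta,y_{\eta,\gamma}) \]
on $E$ is totally symmetric, and $G_{\eta,\xi}=-G_{\xi,\eta}$. Suppose that $\xi_i\in W_C$ and $\alpha_i\in E$ satisfy $\sum_iA_{\xi_i}\alpha_i=0$, and put $h=\sum_ih_{\xi_i,\alpha_i}$. Then $\db h=\sum_i\xi_i\alpha_i$, and
\begin{equation} \label{key}
\int h\,\eta\beta\gamma=\sum_iG_{\xi_i,\eta}(\alpha_i,\beta,\gamma)\qquad\text{for all }\eta\in W_C\, ,\ \beta,\gamma\in E\, .
\end{equation}
\end{prop}
\begin{proof} Applying (\ref{commute}) to $\xi$ gives symmetry in $\alpha,\beta$, and applying it to $\eta$ gives symmetry in $\beta,\gamma$. Exchanging the first and last argument of $\Phi$ gives $G_{\eta,\xi}=-G_{\xi,\eta}$. The hypothesis on the $\alpha_i$ says that the harmonic part of $\sum_i\xi_i\alpha_i$ is zero. So $\sum_iy_{\xi_i,\alpha_i}=h$, and (\ref{key}) follows from (\ref{Phi}).
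\end{proof}

We will repeatedly meet singular primitives of a Beltrami differential $\xi$. Let $p$ be a smooth section of $T$ outside a finite set, with $\db p=\xi$ and of at most polynomial growth near that set. Subtracting a local smooth primitive of $\xi$ shows that $p$ is locally the sum of a smooth and a meromorphic section. Thus $p$ has a polar divisor $D$, and at a pole of order $d$ it has exact size $|x|^{-d}$.

\begin{lem} \label{poles} In this situation $H^0(K-D)\subset\ker A_\xi$. If the class of $\xi$ is non-zero, then $D\neq0$.
\end{lem}
\begin{proof} For $\gamma\in H^0(K-D)$ the function $p\gamma$ is smooth, and $\db(p\gamma)=\xi\gamma$. If $D=0$, then $p$ itself is smooth and $\xi$ is exact.
\end{proof}

\section{Proof of Theorem \ref{main1} (i) and (ii)} \label{single}

\begin{proof}[Proof of (i)] Let $0\neq\xi\in W_C$ and $N=\ker A_\xi$, and write $h_\alpha=h_{\xi,\alpha}$. For $\alpha\in N$ we have $\db h_\alpha=\xi\alpha$. Since $G_{\xi,\xi}=0$, equation (\ref{key}) gives $\int h_\alpha\xi\beta\gamma=0$ for all $\beta,\gamma\in E$. By Noether's theorem there is a smooth section $v_\alpha$ of $T$ with
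\[ \db v_\alpha=h_\alpha\xi\, . \]
It is unique, hence linear in $\alpha$. The function $h_\alpha^2-2v_\alpha\alpha$ is holomorphic, so it is a constant $c(\alpha)$.

Suppose that $\dim N\geq2$. For $\alpha,\beta\in N$ the form $h_\alpha\beta-h_\beta\alpha$ is holomorphic; it is the adjoint form of \cite{cp}, \cite{pz}. By (\ref{null}) it vanishes. Therefore $p=h_\alpha/\alpha$ does not depend on the non-zero element $\alpha\in N$. It satisfies $\db p=\xi$, and we let $D\neq0$ be its polar divisor.

The expression $\alpha p^2-2v_\alpha=c(\alpha)/\alpha$ is linear in $\alpha$. For independent $\alpha,\beta\in N$ this gives
\[ c(\alpha+\beta)\,\alpha\beta=\bigl(c(\alpha)\beta+c(\beta)\alpha\bigr)(\alpha+\beta)\, . \]
As $\alpha^2,\alpha\beta,\beta^2$ are linearly independent, we get $c(\alpha)=0$. Hence $\alpha p^2=2v_\alpha$ is bounded for every $\alpha\in N$, that is, $N\subset H^0(K-2D)$. Lemma \ref{poles} now yields
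\[ H^0(K-D)=N=H^0(K-2D)\, . \]
By Riemann-Roch, $h^0(2D)=h^0(D)+\deg D\geq\deg D+1$. The divisor $2D$ is special and non-zero, and it is not canonical because $h^0(K-2D)\geq2$. This contradicts Clifford's theorem.
\end{proof}

\begin{proof}[Proof of (ii)] The forms of rank at most $g-2$ form a closed cone of codimension three in $\Sym^2E^*$. By (i), the map $\xi\mapsto A_\xi$ embeds $W_C$ as a linear subspace that meets this cone only at the origin. Hence $\dim W_C\leq3$.

Now let $C$ be the quartic $x_1^4+x_2^4+x_3^4=0$, with its group of diagonal automorphisms $\mu_4^3/\mu_4$. The space $E$ has a basis of eigenvectors, with characters $\chi_i(\varepsilon)=\varepsilon_i\varepsilon_1\varepsilon_2\varepsilon_3$. We have $\chi_i^4=\chi_1\chi_2\chi_3=1$, and the nine characters $\chi_i$, $\chi_i^2$, $\chi_i^{-1}$ are distinct. Only the $\chi_i$ and $\chi_i^2$ occur in $\wedge^2E\otimes\overline E$. On the other hand, each $\chi_i^{-1}$ occurs in $H^0(K^2)=\Sym^2E$. By equivariance, the three dual eigenlines of $H^1(T)$ lie in the kernel of (\ref{linear}).
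\end{proof}

\section{Proof of Theorem \ref{main1} (iii)} \label{pencils}

In this section $\Cliff(C)\geq3$, so that $g\geq7$. We assume that $W_C$ contains a two-dimensional subspace $W=\langle\xi,\eta\rangle$ and derive a contradiction.

\begin{lem} \label{kronecker} Let $\zeta\mapsto k_\zeta$ be a linear map $W\to E$ with $A_\zeta k_\zeta=0$ for all $\zeta$. Then it is zero. In particular $\ker A_\xi\cap\ker A_\eta=0$.
\end{lem}
\begin{proof} Otherwise every $A_\zeta$ is singular, so by (i) it has rank $g-1$ for $\zeta\neq0$. The kernels form a line bundle $\oo(-e)\subset E\otimes\oo$ on $\PP W$, with $e\leq1$. By the symmetry of $A_\zeta$ there is an exact sequence of vector bundles
\[ 0\to\oo(-e-1)\to E\otimes\oo(-1)\to E^*\otimes\oo\to\oo(e)\to0\, . \]
Comparing degrees gives $g=2e+1\leq3$, a contradiction. For the last assertion, multiply a common kernel vector by a linear form on $W$.
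\end{proof}

\begin{lem} \label{lambda} There is a $(0,1)$-form $\lambda$ with values in $T^2$ such that $G_{\xi,\eta}(\alpha,\beta,\gamma)=\int\lambda\alpha\beta\gamma$ for all $\alpha,\beta,\gamma\in E$.
\end{lem}
\begin{proof} Let $Q=\sum_i\alpha_i\beta_i\in I_2$ and $\zeta\in W$. The linear form $\sum_i\Phi(y_{\zeta,\alpha_i},z_{\beta_i},\cdot)$ on $\cA$ vanishes on $C^\infty(\Sigma)$ and on all $z_\gamma$. It thus factors through the map $a\mapsto[\db a]\in H^1(\oo)$. So it equals $a\mapsto\int k_\zeta\,\db a$ for a unique $k_\zeta\in E$, which is linear in $\zeta$. Evaluating on $y_{\zeta',\gamma}$ gives
\[ G_{\zeta,\zeta'}(Q\gamma)=A_{\zeta'}(k_\zeta,\gamma)\, . \]
Taking $\zeta'=\zeta$ shows that $A_\zeta k_\zeta=0$, so $k_\zeta=0$ by Lemma \ref{kronecker}. Therefore $G_{\xi,\eta}$ vanishes on $E\cdot I_2$, which equals $I_3$ by Petri's theorem. It thus defines a linear form on $H^0(K^3)$.
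\end{proof}

We give the smooth bundle $K\oplus K\oplus\oo\oplus T\oplus T$ the holomorphic structure whose local holomorphic sections $(\alpha,\beta,h,a,b)$ are the solutions of
\begin{equation} \label{system}
\db\alpha=\db\beta=0\, ,\quad\db h=\xi\alpha+\eta\beta\, ,\quad\db a=h\xi+\lambda\beta\, ,\quad\db b=h\eta-\lambda\alpha\, .
\end{equation}
Call the result $\cU$. The projection $\pi\colon\cU\to K\oplus K$ is holomorphic. By (\ref{system}), so is the non-degenerate quadratic form
\[ h^2-2a\alpha-2b\beta\, . \]

Put $V=\{(\alpha,\beta)\in E\oplus E: A_\xi\alpha+A_\eta\beta=0\}$, so that $\dim V\geq g$. For $(\alpha,\beta)\in V$ let $h=h_{\xi,\alpha}+h_{\eta,\beta}$. By (\ref{key}), Lemma \ref{lambda} and Noether's theorem, the forms $h\xi+\lambda\beta$ and $h\eta-\lambda\alpha$ are $\db$-exact. Hence $V$ lifts linearly to $H^0(\cU)$, and we view it as a subspace of $H^0(\cU)$.

The quadratic form takes constant values on $V$. Let $\rho\leq5$ be its rank on $V$ and let $V'$ be its radical, so that $\dim V'\geq g-\rho\geq2$. Let $\cI\subset\cU$ be the subbundle generically generated by $V'$. It is isotropic and orthogonal to $V$. The form on $V$ is therefore pulled back from a fiber of $\cI^\perp/\cI$, and
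\begin{equation} \label{rho}
\rho\leq5-2\rk\cI\, .
\end{equation}

\begin{lem} \label{line} Let $L$ be a line bundle with a non-zero map to $K\oplus K$. Suppose that the image of $H^0(L)$ contains two independent elements of $V$. Then $h^0(L)\leq g-4$ and $2h^0(L)\leq\deg L-1$.
\end{lem}
\begin{proof} The map is given by two sections of $K\otimes L^{-1}$. If they were linearly dependent, then some $A_\zeta$ with $\zeta\neq0$ would have two independent kernel vectors, against~(i). So $h^0(L)$ and $h^1(L)$ are both at least two, and the inequalities follow from $\Cliff(C)\geq3$.
\end{proof}

By (\ref{rho}) we have $\dim V'\geq g-3$. Lemma \ref{line} then shows that $\pi(\cI)$ does not have rank one. Hence $\cI$ has rank two, $\pi|_\cI$ is generically an isomorphism, and $\dim V'\geq g-1$.

\begin{lem} We have $\deg\cI\leq2g-4$.
\end{lem}
\begin{proof} Let $Z$ be the divisor of $\det\pi|_\cI$, so that $\deg\cI=4g-4-\deg Z$. Outside $Z$, the bundle $\cI$ is given by equations
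\[ h=p\alpha+q\beta\, ,\qquad a=a_1\alpha+a_2\beta\, ,\qquad b=b_1\alpha+b_2\beta\, . \]
By Cramer's rule all six coefficients are $O(|x|^{-m})$ at a point of multiplicity $m$ in $Z$. From (\ref{system}) we get $\db p=\xi$ and $\db q=\eta$. Let $D$ be the least divisor that dominates the polar divisors of $p$ and $q$. Lemmas \ref{poles} and \ref{kronecker} give $H^0(K-D)=0$, so $\deg D\geq g$. Since $\cI$ is isotropic, we have $p^2=2a_1$ and $q^2=2b_2$. Thus $Z\geq2D$.
\end{proof}

We conclude with an argument of K.~Paranjape and S.~Ramanan \cite{pr}. By Clifford's theorem $h^0(\det\cI)\leq g-1$. The cone of decomposable elements in $\wedge^2V'$ has dimension $2\dim V'-3\geq2g-5>g-1$. So it meets the kernel of $\wedge^2V'\to H^0(\det\cI)$ outside the origin. This gives a line subbundle $L_1\subset\cI$ containing two independent elements of $V'$. The quotient $L_2=\cI/L_1$ has a non-zero section, so $0\leq\deg L_2\leq2g-4$. Lemma \ref{line} and Clifford's theorem now give
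\[ 2g-2\leq2h^0(L_1)+2h^0(L_2)\leq(\deg L_1-1)+(\deg L_2+2)\leq2g-3\, . \]
This contradiction completes the proof of Theorem \ref{main1}. \qed

\section{The Wahl map and the normal bundle} \label{wahl}

In this section $g\geq12$ and $C\in\mm_g^W$. We prove three lemmas on the canonical curve $C\subset\PP=\PP(E^*)$.

Choose a basis $\alpha_1,\ldots,\alpha_g$ of $E$. This identifies $E^*$ with $\CC^g$, and $\bal=(\alpha_i)$ is a section of $E^*\otimes K$. Let $J^1K$ be the bundle of $1$-jets of sections of $K$. The evaluation map $E\otimes\oo\to J^1K$ is surjective. Dually we obtain an exact sequence
\begin{equation} \label{normal}
0\to P\to E^*\otimes\oo\to\cN\to0\, ,\qquad P=(J^1K)^*\, .
\end{equation}
The fiber $P_x$ is the plane spanned by $\bal$ and $\bal'$, and $\cN$ is the normal bundle of $C$ in $\PP$ twisted by $T$. We view $Q\in I_2$ as a symmetric bilinear form on $E^*$. It satisfies $Q(\bal,\bal)=Q(\bal,\bal')=0$, so $Q(\bal,\cdot)$ is a holomorphic map $\cN\to K$. The first lemma is standard.

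\begin{lem} \label{span} The sections $j^1\alpha\otimes\beta$ with $\alpha,\beta\in E$ span $H^0(J^1K\otimes K)$. Moreover $H^0(\cN\otimes T)=0$.
\end{lem}
\begin{proof} Consider the sequence $0\to K^3\to J^1K\otimes K\to K^2\to0$. The given sections span $H^0(K^2)$ by Noether's theorem. Their alternating combinations span $H^0(K^3)$, since the Wahl map is surjective. This proves the first assertion.

Dually, $H^1(P)\to E^*\otimes H^1(\oo)$ is injective, so $h^0(\cN)\leq g$ by (\ref{normal}). If $s$ were a non-zero section of $\cN\otimes T$, we would get $H^0(\cN)=E\cdot s$. But $\cN$ is globally generated of rank $g-2>1$.
\end{proof}

The second lemma uses a theorem of E.~Arbarello, A.~Bruno and E.~Sernesi \cite{abs}: if $g\geq11$ and $\Cliff(C)\geq3$, then the ideal sheaf $\cI_C$ of the canonical curve satisfies $H^1(\PP,\cI_C^2(3))=0$.

\begin{lem} \label{syzygy} Let $\tau$ be a trilinear form on $E$ that is alternating in its first two arguments. Assume that its total alternation is zero, and that it vanishes on $E\otimes I_2$. Then there is a $(0,1)$-form $\kappa$ with values in $T^3$ such that $\tau(\alpha,\beta,\gamma)=\int\kappa\Wr(\alpha,\beta)\gamma$.
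\end{lem}
\begin{proof} View $E$ as the space of linear forms on $\PP$. By the Koszul complex, the map $u\otimes v\otimes w\mapsto w(u\,dv-v\,du)$ identifies $(\wedge^2E\otimes E)/\wedge^3E$ with $H^0(\PP,\Omega^1_\PP(3))$. So $\tau$ is a linear form on the latter space. The vanishing on $E\otimes I_2$ says that $\tau$ kills the forms
\begin{equation} \label{generators}
u\,dQ-2Q\,du\, ,\qquad u\in E\, ,\ Q\in I_2\, .
\end{equation}
It suffices to show that these span the kernel of the pullback map $H^0(\PP,\Omega^1_\PP(3))\to H^0(K^4)$.

Let $\omega$ lie in this kernel. Its restriction to $C$ is a section of $\cI_C/\cI_C^2(3)$. By the theorem just quoted, it is the restriction of $dF$ for some $F\in I_3$. By Petri's theorem $F=\sum_lu_lQ_l$ with $Q_l\in I_2$. After subtracting $\sum_l(u_l\,dQ_l-2Q_l\,du_l)$, we may assume that $\omega$ vanishes in $\Omega^1_\PP(3)|_C$.

Then $\omega=\sum_lQ_l\,du_l$ for certain new $Q_l\in I_2$ and $u_l\in E$, and the Euler relation gives $\sum_lu_lQ_l=0$. Differentiating this identity shows that $\sum_l(u_l\,dQ_l-2Q_l\,du_l)=-3\omega$. So $\omega$ is a combination of the forms (\ref{generators}).
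\end{proof}

\begin{lem} \label{ramification} Let $E'\subset E$ have codimension at most three, and let $R$ be the divisor of common zeros of the sections $\Wr(\alpha,\beta)$ with $\alpha,\beta\in E'$. Then $\deg R\leq9$.
\end{lem}
\begin{proof} Let $B$ be the base divisor of $E'$, of degree $b$. Let $\phi\colon C\to C'\subset\PP^r$ be the map defined by $E'$, with image $C'$, so that $r\geq g-4$. We have $R=2B+R_0$, where $R_0$ is the divisor of zeros of $d\phi$. Castelnuovo's bound for the arithmetic genus of an integral non-degenerate curve \cite[Chapter~3]{jh} reads
\[ p_a(C')\leq\sum_{j\geq1}\max\{0,\ \deg C'-1-j(r-1)\}\, . \]
Since $\deg C'\geq g-4$ and $3(g-4)>2g-2$, the map $\phi$ has degree one or two.

Suppose that $\phi$ has degree two. Then $\deg C'\leq g-1$, so $p_a(C')\leq3$. Thus $C$ is a double cover of a curve $C_0$ of genus $g_0\leq3$, with branch divisor $B_0$ of degree $2g+2-4g_0$. The invariant part of $H^0(K^3)$ is $H^0(C_0,K_{C_0}^3(B_0))$, of dimension $2g+g_0-3$. The anti-invariant part therefore has dimension $3g-2-g_0$. The anti-invariant part of $\wedge^2E$ has the smaller dimension $g_0(g-g_0)$. This contradicts the surjectivity of the Wahl map.

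So $\phi$ is birational and $\deg C'=2g-2-b$. As $g\geq12$, we obtain
\[ g\leq p_a(C')\leq\max\{0,g+2-b\}+\max\{0,7-b\}\, . \]
This forces $b\leq7$ and $p_a(C')\leq g+9-2b$. A branch of $C'$ of multiplicity $m$ contributes $m-1$ to $R_0$, and at least $m-1$ to $p_a(C')-g$. Hence $\deg R_0\leq9-2b$.
\end{proof}

\section{Proof of Theorem \ref{main2}} \label{paths}

Suppose that there is a non-constant smooth path over $\mm_g^W$ along which $\nu$ is constant. We may assume that its velocity at $t=0$ is non-zero. Near $t=0$ we lift it to a smooth family $C_t$ of complex structures on $\Sigma$. Put $C=C_0$, and let
\[ \mu_t=t\,\xi+\tfrac12t^2\xi_2+O(t^3) \]
be the Beltrami coefficient of $C_t$ with respect to $C$. The class of $\xi$ is a non-zero element of $W_C$.

By Lemma \ref{derivative} we can choose the constants in a smooth family of harmonic splittings $\sigma_t$ so that $\Phi[\sigma_t]=0$ for all $t$, where $\Phi=\Phi_{\sigma_0}$. Let $\alpha_1(t),\ldots,\alpha_g(t)$ be any smooth frame of holomorphic forms on $C_t$, and put $z_i=\sigma_t[\alpha_i(t)]$. As in (\ref{commute}), we have $\Phi(z_i,z_j,\cdot)=0$ for all $t$.

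\begin{lem} \label{jets} For all $t$, the tensor $\Phi(\ddot z_i,z_j,\dot z_k)$ is totally symmetric, and
\[ \Phi(\dot z_i,z_j,\dot z_k)=0\, ,\qquad\Phi(\dot z_i,\dot z_j,\dot z_k)=0\, . \]
\end{lem}
\begin{proof} Differentiating $\Phi(z_i,z_j,\cdot)=0$ once shows that $\Phi(\dot z_i,z_j,\cdot)$ is symmetric in $i,j$. So $\Phi(\dot z_i,z_j,\dot z_k)$ is symmetric in $i,j$ and alternating in $i,k$, and hence zero. It also follows that $\Gamma_{ijk}=\Phi(\ddot z_i,z_j,\dot z_k)$ is symmetric in $j,k$. Differentiating twice and evaluating on $\dot z_k$ gives
\[ \Gamma_{ijk}-\Gamma_{jik}+2\,\Phi(\dot z_i,\dot z_j,\dot z_k)=0\, . \]
Alternation over $i,j,k$ shows that the last term is zero. Then $\Gamma$ is symmetric in $i,j$ as well.
\end{proof}

From now on all derivatives are evaluated at $t=0$. Put $\alpha_i=\partial z_i$ and $\beta_i=\partial\dot z_i$. The $\beta_i$ are smooth sections of $K$. The Beltrami equation $\db z_i=\mu_t\,\partial z_i$ gives
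\begin{equation} \label{beltrami}
\db\dot z_i=\xi\alpha_i\, ,\qquad\db\beta_i=(\xi\alpha_i)'\, ,\qquad\db\ddot z_i=\xi_2\alpha_i+2\xi\beta_i\, .
\end{equation}
Consequently
\begin{equation} \label{wedge}
\begin{gathered}
d\dot z_j\wedge d\dot z_k=\xi\,(\beta_j\alpha_k-\beta_k\alpha_j)\,dx\wedge d\bar x\, ,\\
\db(\beta_j\alpha_k-\beta_k\alpha_j)=-\xi\Wr(\alpha_j,\alpha_k)\, .
\end{gathered}
\end{equation}

\begin{prop} \label{invertible} The form $A_\xi$ is non-degenerate.
\end{prop}
\begin{proof} Otherwise choose the frame so that $\alpha=\alpha_1$ lies in $\ker A_\xi$. The class of $d\dot z_1$ is then that of a holomorphic form. After subtracting from $z_1$ a combination of the $tz_j$, we may assume that $h=\dot z_1$ is a function on $C$. It satisfies $\db h=\xi\alpha$.

The identity $\Phi(h,z_j,\dot z_k)=0$ and Noether's theorem give $h\xi=\db v$ for a smooth section $v$ of $T$. The identity $\Phi(h,\dot z_j,\dot z_k)=0$, together with (\ref{wedge}) and an integration by parts, gives $\int v\xi\Wr(\alpha_j,\alpha_k)=0$. As the Wahl map is surjective, $v\xi=\db u$ for a smooth section $u$ of $T^2$.

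The function $c=h^2-2v\alpha$ is constant, and $\db(hv-3u\alpha)=c\,\xi$. Since $\xi$ is not exact, $c=0$. Since $H^0(T)=0$, it follows that $hv=3u\alpha$. For $p=h/\alpha$ we find that $\alpha p^3=6u$ is bounded. Hence the polar divisor $D$ of $p$ satisfies $3\deg D\leq2g-2$. By Lemma \ref{poles} we get $\dim\ker A_\xi\geq(g+2)/3$. This contradicts Theorem~\ref{main1}~(i).
\end{proof}

By Proposition \ref{invertible}, the classes of the $dz_i$ and $d\dot z_i$ span $H^1(\Sigma,\CC)$. Changing the frame by a matrix $M(t)$ with $M(0)=1$ adds $2\dot M\dot z+\ddot Mz$ to $\ddot z$. We may therefore assume that each $f_i=\ddot z_i$ is a function on $C$. These are the inhomogeneous terms of the Picard-Fuchs equations, as in Manin's work \cite{manin}.

Write $\bal$, $\bbe$, $\bff$ for the vectors in $E^*$ with entries $\alpha_i$, $\beta_i$, $f_i$, and put $u\odot v=u\otimes v+v\otimes u$.

\begin{prop} \label{gram} There are a smooth section $\ba$ of $E^*\otimes T$ and a constant symmetric tensor $c\in E^*\otimes E^*$ of rank at most seven such that, at every point $x\in C$,
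\begin{equation} \label{congruence}
\bff\otimes\bff-2\,\ba\odot\bbe=c\qquad\text{in }\cN_x\otimes\cN_x\, .
\end{equation}
\end{prop}
\begin{proof} By Lemma \ref{jets} the tensor $\int f_i\xi\alpha_j\alpha_k$ is totally symmetric. It vanishes on $E\cdot I_2=I_3$, so it equals $\int\lambda\alpha_i\alpha_j\alpha_k$ for some $(0,1)$-form $\lambda$ with values in $T^2$. By Noether's theorem there are smooth sections $a_i$ of $T$ with
\begin{equation} \label{a}
\db a_i=\xi f_i-\lambda\alpha_i\, .
\end{equation}
Put $\ba=(a_i)$. Differentiating the identity $\Phi(\dot z_i,\dot z_j,\dot z_k)=0$ in $t$ and using (\ref{wedge}) gives $\int\xi\,\bff\wedge\bbe\wedge\bal=0$ in $\wedge^3E^*$. We substitute (\ref{a}) and integrate by parts, using (\ref{beltrami}), to obtain
\begin{equation} \label{third}
\int\xi\,\ba\wedge\bal'\wedge\bal=0\, .
\end{equation}

For a local holomorphic section $\gamma$ of $K$ put
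\[ L_i(\gamma)=(\xi_2f_i+2\lambda\beta_i)\,\gamma-2a_i\,(\xi\gamma)'\, . \]
This is a $(0,1)$-form, independent of the coordinate, and it depends only on the $1$-jet of $\gamma$. So $L_i$ is a $(0,1)$-form with values in $P=(J^1K)^*$. From (\ref{beltrami}) and (\ref{a}) we compute
\begin{equation} \label{dbar}
\db\,(f_if_j-2a_i\beta_j-2a_j\beta_i)=L_i(\alpha_j)+L_j(\alpha_i)\, .
\end{equation}

Consider the tensor $\tau_{ijk}=\int L_i(\alpha_j)\,\alpha_k$. It is alternating in $i,j$ by (\ref{dbar}). Its total alternation is zero by (\ref{third}). It vanishes on $E\otimes I_2$, because $Q(\bal,\bal)=Q(\bal',\bal)=0$ for $Q\in I_2$. Lemma \ref{syzygy} therefore gives
\[ \tau_{ijk}=\int\kappa\Wr(\alpha_i,\alpha_j)\,\alpha_k\, . \]
So the $P$-valued form $L_i-\kappa\Wr(\alpha_i,\cdot)$ pairs to zero with all $j^1\alpha_j\otimes\alpha_k$. By Lemma \ref{span} and Serre duality, it equals $\db S_i$ for a smooth section $S_i$ of $P$. Since $\Wr$ is alternating, (\ref{dbar}) shows that
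\[ c_{ij}=f_if_j-2a_i\beta_j-2a_j\beta_i-S_i(\alpha_j)-S_j(\alpha_i) \]
is holomorphic, hence constant. Locally $S_i(\gamma)=b_i\gamma'+e_i\gamma$, so that
\[ c=\bff\otimes\bff-2\,\ba\odot\bbe-\mathbf{b}\odot\bal'-\mathbf{e}\odot\bal\, . \]
Both assertions follow.
\end{proof}

Let $U\subset E^*$ be the image of $c\colon E\to E^*$, and let $E'\subset E$ be its annihilator. As $\dim E'\geq g-7\geq2$, some Wronskian of two elements of $E'$ is non-zero. So $U\cap P_x=0$ for all but finitely many $x$. At such a point $U$ embeds in $\cN_x$, and (\ref{congruence}) shows that $\dim U\leq3$. By (\ref{beltrami}), the image of $\bbe$ in $\cN\otimes K$ is holomorphic. Hence $\bbe(x)\in U+P_x$ holds either for all but finitely many $x$, or for only finitely many $x$.

\begin{proof}[The first case] Outside the divisor $R$ of Lemma \ref{ramification} we can write
\[ \bal\wedge\bbe=p\,\bal\wedge\bal'\qquad\text{in }\wedge^2(E')^*\, , \]
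with $p$ a section of $T$. By (\ref{wedge}) we have $\db p=\xi$, and the polar divisor of $p$ is at most $R$. Since $\deg R\leq9<g$, Lemma \ref{poles} shows that $A_\xi$ has a kernel. This contradicts Proposition \ref{invertible}.
\end{proof}

\begin{proof}[The second case] Outside a finite set, $U$ embeds in $\cN_x/\CC\bbe(x)$. In this quotient (\ref{congruence}) reads $c=\bff\otimes\bff$. Hence $c=\bu\otimes\bu$ for a constant vector $\bu$, and $\bff=\pm\bu$ in the quotient. If $\bu\neq0$, the sign is locally constant on the connected complement of a finite set. Replacing $\bu$ by $-\bu$ if necessary, we have on this complement
\begin{equation} \label{pde}
\bff\equiv\bu+2p\,\bbe+q\,\bal'\pmod{\bal}\, ,
\end{equation}
where $p$ and $q$ are smooth sections of $T$ and $T^2$.

Applying $\db$ to (\ref{pde}) and using (\ref{beltrami}), we get
\[ 2\xi\bbe\equiv2(\db p)\,\bbe+(2p\xi+\db q)\,\bal'\pmod{\bal}\, . \]
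Thus $\db p=\xi$ and $\db q=-2p\xi$, so that $m=q+p^2$ is holomorphic outside the finite set. Because $\bal\wedge\bal'$ vanishes nowhere, (\ref{pde}) also gives
\begin{equation} \label{growth}
|q|=O(1+|p|)
\end{equation}
near each of the omitted points.

Now we pass to $\cN$. There (\ref{pde}) reads $\bff=\bu+2p\bbe$, so $p\bbe$ is bounded. By (\ref{growth}), so is $q\bbe$. Substituting in (\ref{congruence}) gives $\ba\odot\bbe=(p\bu+p^2\bbe)\odot\bbe$, whence $\ba=p\bu+p^2\bbe$ in $\cN\otimes T$. The section
\[ \bs=m\bbe+p\bu=\ba+q\bbe \]
of $\cN\otimes T$ is therefore bounded, and it satisfies $\db\bs=\xi\bu$. By the removable singularity theorem it extends smoothly to $C$.

For $Q\in I_2$ we obtain $\db\,Q(\bal,\bs)=\xi\,Q(\bal,\bu)$. The holomorphic form $Q(\bal,\bu)$ thus lies in $\ker A_\xi=0$. This means that $\bu$ is in the kernel of every quadric containing $C$. The intersection of these quadrics is $C$, which is not a cone, so $\bu=0$.

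It follows that $\bs=m\bbe$ is a holomorphic section of $\cN\otimes T$, and it is zero by Lemma \ref{span}. As $\bbe$ is generically non-zero in $\cN$, we get $m=0$, that is, $q=-p^2$. Then (\ref{growth}) forces $p$ to be bounded. By Lemma \ref{poles} the class of $\xi$ is zero, a contradiction.
\end{proof}

Both cases are impossible, and Theorem \ref{main2} is proved.

\section{Torsion loci and Gross-Schoen heights} \label{torsion}

We add a level structure where necessary, so that $\mm_g$ is smooth.

\begin{proof}[Proof of Corollary \ref{cor1}] The three conditions on a curve are Zariski open. If one of them holds somewhere on $Y$, it holds at a general smooth point $C$ of $Y$. The tangent space to $Y$ at $C$ lies in $W_C$, so Theorem \ref{main1} gives the first two assertions. The third follows from Theorem \ref{main2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}] Let $Y$ be the Zariski closure over $\overline{\qq}$ of the moduli point of $C$, so that $\dim Y=d$. Suppose that the Ceresa cycle of $C$, for some choice of Abel-Jacobi embedding, is killed by $n>0$ in the Chow group. The same then holds for all conjugates of $C$ under $\mathrm{Aut}(\CC/\overline{\qq})$. These conjugates fill the complement in $Y(\CC)$ of countably many proper subvarieties, so they are dense in the analytic topology. By continuity $n\nu=0$ along $Y$, and Corollary \ref{cor1} applies.
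\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}] By Theorems \ref{main2} and \ref{gaozhang}, the curves in question have bounded Faltings height. The assertion follows from the Northcott property of the Faltings height and Torelli's theorem.
\end{proof}

Taking $B=0$ and using (\ref{zhang}), we see that all but finitely many curves in $\mm_g^W$ of bounded degree over $\qq$ satisfy
\[ \omega_a^2>\frac{2g-2}{2g+1}\,\varphi(C)\, . \]
This is the strict form of the inequality that Zhang \cite{zh} derives from the arithmetic Hodge index conjecture.

\begin{remark} We do not prove that $W_C=0$ for every $C\in\mm_g^W$. Theorem~\ref{main1} leaves room for one null direction, and Theorem \ref{main2} shows only that such directions cannot be integrated to a path. We also do not know whether the hypothesis on the Wahl map in Theorem \ref{main2} can be dropped. By Corollary \ref{cor1}, a counterexample would be a family of dimension exactly one, whose general member is a hyperplane section of a surface other than a cone.
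\end{remark}

\end{document}
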